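\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Polynomial effective birationality]{A polynomial bound for effective birationality of singular polarized varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

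\begin{abstract}
Let $X$ be an $\epsilon$-lc projective variety and $H$ a nef and big Weil divisor such that $H-K_X$ is pseudo-effective. We prove that $|mH|$ is birational for all $m\geq (2/\epsilon)^c$, where $c$ depends only on the dimension. In particular, the volume of $H$ is bounded from below by a power of $\epsilon/2$. This answers in every dimension a question raised by Bie for surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\bC$, and our terminology follows \cite{KM}.

\begin{definition}
A \emph{sub-pair} $(X,B)$ is a normal projective variety $X$ with a $\bQ$-divisor $B$ such that $K_X+B$ is $\bQ$-Cartier. It is a \emph{pair} if $B\geq 0$. For $0<\epsilon\leq 1$, a sub-pair is \emph{$\epsilon$-lc} if every prime divisor over $X$ has log discrepancy at least $\epsilon$. The variety $X$ is $\epsilon$-lc if $(X,0)$ is.
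\end{definition}

Nef divisors are always assumed to be $\bQ$-Cartier. A linear system is called \emph{birational} if it defines a birational map onto its image. We are interested in the following theorem of Birkar.

\begin{thm}[{\cite[Theorem 1.1]{Bir23}}]\label{birkar}
Fix an integer $d>0$ and $0<\epsilon\leq 1$. There exists an integer $m(d,\epsilon)$ with the following property: if $X$ is an $\epsilon$-lc projective variety of dimension $d$, and $H$ is a nef and big Weil divisor such that $H-K_X$ is pseudo-effective, then $|mH|$ and $|K_X+mH|$ are birational for all $m\geq m(d,\epsilon)$.
\end{thm}

This covers canonical divisors of minimal varieties of general type, anti-canonical divisors of Fano varieties, and arbitrary polarizations of Calabi--Yau varieties. The number $m(d,\epsilon)$ must grow at least like a power of $1/\epsilon$. For example, $\bP(1,1,r)$ is $\frac2r$-lc for $r\geq 2$, and $|\OO(m)|$ is birational only for $m\geq r$. The proof in \cite{Bir23} gives no rate of growth, so it is natural to ask:

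\begin{ques}\label{ques}
In Theorem \ref{birkar}, is $m(d,\epsilon)$ bounded by a polynomial in $1/\epsilon$? Is there at least a polynomial lower bound for $H^d$ in terms of $\epsilon$?
\end{ques}

For surfaces, Bie obtained a sharp quadratic lower bound for the anti-canonical volume of a weak Fano surface \cite{Bie1}. For polarizations of $\epsilon$-lc log Calabi--Yau surface pairs, he proved a lower bound of order $\epsilon^9$ up to a logarithmic factor, and showed that the exponent cannot be less than $7$ \cite[Theorems 1.4 and 10.2]{Bie2}. His argument uses the $\epsilon$-lc Calabi--Yau boundary. Without such a boundary, the polynomial lower bound for $H^2$ is left as an open problem in \cite[\S 10.4]{Bie2}.

Our main theorem answers Question \ref{ques} in all dimensions.

\begin{thm}\label{main}
Fix an integer $d>0$. There exists a number $c$ depending only on $d$ with the following property. Let $0<\epsilon\leq 1$, let $X$ be an $\epsilon$-lc projective variety of dimension $d$, and let $H$ be a nef and big Weil divisor such that $H-K_X$ is pseudo-effective. Then $|mH|$ and $|K_X+mH|$ are birational for all integers $m\geq (2/\epsilon)^c$, and
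$$H^d\geq (\epsilon/2)^{c}.$$
\end{thm}

We do not determine the optimal exponent.

\section{Description of the proof}
Fix $d$. For real numbers $u$ and $w\geq 1$, we write
$$u\preccurlyeq w$$
if $u\leq (2w)^c$ for some $c$ depending only on $d$. This relation is transitive, and is preserved by taking sums and products of boundedly many left-hand sides.

The restriction of a Weil divisor to a subvariety is only a $\bQ$-divisor, so we work in the following class.

\begin{definition}
Let $(X,B)$ be a pair and $H$ a $\bQ$-Cartier $\bQ$-divisor. For a prime divisor $D$, let $r_D$ be the denominator of $\mult_DH$. We say that $H$ is \emph{adapted} to $B$ if $\mult_DB\geq 1-1/r_D$ for all $D$. The \emph{local index} of $H$ at a point is the least integer $r>0$ such that $rH$ is an integral Cartier divisor near that point.

We call $(X,B,H)$ a \emph{polarized pair} if $(X,B)$ is a klt pair, $H$ is nef, big and adapted to $B$, and $H-(K_X+B)$ is pseudo-effective.
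\end{definition}

Let $m(H)$ be the least positive integer $m$ such that $mH$ is potentially birational (Definition \ref{def pb}). The first step bounds $m(H)$ by the local indices, with no reference to $\epsilon$.

\begin{thm}\label{thm index}
Let $(X,B,H)$ be a polarized pair of dimension at most $d$. If the local index of $H$ is at most $r$ at every point, then $m(H)\preccurlyeq r$.
\end{thm}

The global Cartier index of $H$ could be as large as ${\rm lcm}(1,\dots,r)$, which is exponential in $r$. The point is that on a suitable non-klt center only boundedly many denominators contribute to the degree of $H$.

The local indices of an $\epsilon$-lc variety are unbounded, as $A_n$-singularities show. The second step treats a case in which they can be controlled.

\begin{thm}\label{thm lc}
Let $(X,B)$ be a $\bQ$-factorial $\epsilon$-lc pair of dimension at most $d$. Assume that $K_X+B\sim_\bQ H$ for a nef and big Weil divisor $H$, and that $2H-B$ is pseudo-effective. Then $m(H)\preccurlyeq 1/\epsilon$.
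\end{thm}

Here we follow the method of Hacon--M\textsuperscript{c}Kernan--Xu \cite{HMX13, HMX14} and Birkar \cite{Bir19, Bir23}: cut down non-klt centers, apply adjunction, and pass to birational models of the centers. The main difficulty is that our models have degree polynomial in $1/\epsilon$, and we have no polynomial control on their log resolutions. We project them to projective space instead, and use the following estimate, in which $A$ denotes log discrepancy.

\begin{thm}\label{thm gap}
Let $k\leq d$ and $D$ be positive integers, and let $(\bP^k,\Gamma)$ be an $\epsilon$-lc sub-pair. Write $\Gamma=\Gamma^+-\Gamma^-$ with $\Gamma^\pm$ effective and without common components. Assume that $\deg\Supp\Gamma^+\leq D$ and $\deg\Gamma^-\leq D$. Then there exists $0<\delta\leq 1$ with $1/\delta\preccurlyeq D/\epsilon$ such that
$$A_{\bP^k,\Gamma}(v)\geq \delta A_{\bP^k}(v)$$
for every divisorial valuation $v$.
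\end{thm}

Estimates of this kind, without the polynomial rate, go back to \cite{Bir19, Bir21}. Our proof makes a valuation monomial with respect to polynomials of controlled degree, built from derivatives and resultants as in cylindrical algebraic decomposition \cite{Col}. It then applies Diophantine approximation, which is the familiar tool in the toric and surface cases (cf.\ \cite{Amb, Chen}). Theorem \ref{thm gap} bounds local volumes from below, and these bound local indices by the work of Xu and Zhuang \cite{XZ}.

The last step reduces Theorem \ref{main} to Theorem \ref{thm lc} by the Minimal Model Program. For this we need $K_X+tH$ to be pseudo-effective for some $t\preccurlyeq 1/\epsilon$. If this fails, the cone over a general fiber of a Mori fiber space is a Fano variety of very large volume. This contradicts the following polynomial form of the Weak BAB Conjecture, due to Bie, Du and Yu (see \cite{JZ} for dimension three).

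\begin{thm}[\cite{BDY}]\label{bab}
If $Y$ is an $\epsilon$-lc Fano variety of dimension $n\leq d+1$, then $(-K_Y)^n\preccurlyeq 1/\epsilon$.
\end{thm}

Section \ref{sec pre} collects the tools we need. Theorems \ref{thm gap}, \ref{thm index}, \ref{thm lc} and \ref{main} are proved in Sections \ref{sec gap}, \ref{sec index}, \ref{sec lc} and \ref{sec main} respectively.

\section{Preliminaries}\label{sec pre}
For $\bQ$-divisors we write $D\leq_\bQ D'$ if $D'-D$ is $\bQ$-linearly equivalent to an effective $\bQ$-divisor.

\subsection{Log discrepancies}
A \emph{divisorial valuation} of a function field $K$ is a valuation $v=q\cdot\ord_E$, where $q\in\bQ_{>0}$ and $E$ is a prime divisor on a normal model of $K$. The log discrepancy $A_{X,B}(v)$ is $q$ times that of $E$. For a nonzero rational $l$-canonical form $\omega$, put
$$A_\omega(v)=q\Big(1+\frac{\ord_E\omega}{l}\Big),$$
and put $A_\omega(v)=0$ if $v$ is trivial. Thus $A_\omega=A_{X,B}$ for $B=-\frac1l\ddiv\omega$. We use the following standard facts.
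\begin{itemize}
\item[(V1)] $A_{g\omega}(v)=A_\omega(v)+v(g)/l$ for $g\in K^*$.
\item[(V2)] If $K/K'$ is finite and $\omega$ comes from $K'$, then $A_\omega(v)=A_\omega(v|_{K'})$.
\item[(V3)] Let $f=(f_1,\dots,f_k)$ be a transcendence basis and $\dlog f=\bigwedge_j df_j/f_j$. Then $A_{\dlog f}(v)\geq 0$, with equality if $v|_{\bC(f)}$ is monomial in $f_1,\dots,f_k$.
\item[(V4)] Let $[K:K']=e$, let $T^e+p_1T^{e-1}+\dots+p_e$ be the characteristic polynomial of $g\in K^*$, and let $u$ be a trivial or divisorial valuation of $K'$. Then
$$\min\{v(g)\mid v\text{ extends }u\}=\min_i u(p_i)/i.$$
If $u$ is nontrivial and $\bZ$-valued, each extension is $q\cdot\ord_E$ with $q\geq 1/e$.
\item[(V5)] $v(R)\leq \deg R\cdot A_{\bP^k}(v)$ for every effective $\bQ$-divisor $R$ on $\bP^k$.
\end{itemize}

\subsection{Potentially birational divisors}
\begin{definition}[{cf.\ \cite[Definition 2.3.3]{HMX13}}]\label{def pb}
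A big $\bQ$-Cartier $\bQ$-divisor $D$ on a normal projective variety $X$ is \emph{potentially birational} if there is a countable union $Z\supset\Sing X$ of proper closed subsets with the following property. For any distinct points $x,y\notin Z$, after possibly switching them, there is $0\leq\Delta\sim_\bQ aD$ with $a<1$ such that $(X,\Delta)$ is lc at $x$, has $\{x\}$ as a non-klt center, and is not klt at $y$.
\end{definition}

If $D$ is potentially birational, then $|K_X+\lceil D\rceil|$ is birational \cite[Lemma 2.3.4]{HMX13}. (There $Z$ is closed, but the proof treats each pair of points separately, and a linear system separating all pairs of distinct points outside $Z$ is birational.) If $D$ is potentially birational and $D'-D$ is $\bQ$-Cartier and pseudo-effective, then $D'$ is potentially birational.

The next lemma is the usual procedure of cutting down non-klt centers.

\begin{lem}[{\cite[Theorem 2.3.5]{HMX13}, \cite[2.31]{Bir19}}]\label{cut}
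Let $(X,B)$ be a klt pair of dimension at most $d$ and $H$ a nef and big $\bQ$-divisor. For any distinct points $x,y$ in a dense open subset of $X$, there are subvarieties $G_0=X,G_1,\dots,G_s$ of dimensions $k_0>k_1>\dots>k_s=0$, and effective divisors $\Delta_i\sim_\bQ a_iH$ with $a_0=0$, such that:
\begin{itemize}
\item[(i)] for each $i\geq1$, after possibly switching $x$ and $y$, the pair $(X,B+\Delta_i)$ is not klt at $y$, is lc at $x$, and has a unique non-klt place whose center contains $x$, this center being $G_i$;
\item[(ii)] for $i<s$, the divisor $H|_{G_i}$ is big, and
$$a_{i+1}\leq a_i+2dt_i+1,\qquad\text{where } t_i=(H^{k_i}\cdot G_i)^{-1/k_i}.$$
\end{itemize}
\end{lem}

Indeed, each step uses an ample $\bQ$-divisor $D$ with $D^{k_i}\cdot G_i>2k_i^{k_i}$, followed by tie-breaking of arbitrarily small cost. When $H$ is only nef and big, fix $E\geq 0$ such that $H-\theta E$ is ample for all small rational $\theta>0$, take $x,y\notin\Supp E$, and use multiples of $H-\theta E$.

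\subsection{Adjunction for non-klt centers}\label{sub adj}
We recall the construction in \cite[Theorem 4.2]{HMX14} and \cite[3.9]{Bir19}. Let $(X,B)$ be a klt pair of dimension at most $d$, and $\Delta\geq0$ a $\bQ$-Cartier $\bQ$-divisor. Let $G\subsetneq X$ be a subvariety not contained in $\Sing X\cup\Supp B$, with normalization $F$. Assume that $(X,B+\Delta)$ is lc at the generic point of $G$ and has a unique non-klt place with center $G$.

From $B+\Delta$ one constructs a projective birational morphism $\psi:Y\to X$ with $Y$ $\bQ$-factorial, and a prime divisor $S\subset Y$ with an induced contraction $h:S\to F$. Let $B_Y$ be the sum of $\psi_*^{-1}B$ and the reduced divisor formed by $S$ and the $\psi$-exceptional divisors. Then $(Y,B_Y)$ is dlt. Write $K_S+B_S=(K_Y+B_Y)|_S$. The boundary $\Theta$ on $F$ is defined as follows: for a prime divisor $D\subset F$, the number $1-\mult_D\Theta$ is the log canonical threshold of $h^*D$ with respect to $(S,B_S)$ over the generic point of $D$.

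\begin{thm}[{\cite[Theorems 1.1 and 4.2]{HMX14}, \cite[Theorems 3.11 and 3.12]{Bir19}}]\label{adj}
In this situation the following hold.
\begin{itemize}
\item[(i)] $(K_X+B+\Delta)|_F-(K_F+\Theta)$ is pseudo-effective.
\item[(ii)] There is an integer $\kappa\geq2$ depending only on $d$ such that, if $B=0$, the nonzero coefficients of $\Theta$ are at least $1/\kappa$.
\item[(iii)] If $(X,B)$ is $\epsilon$-lc and $G$ is a general member of a covering family, then there is an $\epsilon$-lc sub-pair $(F,\Lambda)$ with $K_F+\Lambda\sim_\bQ(K_X+B)|_F$ and $\Lambda\leq\Theta$.
\end{itemize}
\end{thm}

We need two further properties of $\Theta$.

\begin{lem}\label{theta}
Keep the notation above.
\begin{itemize}
\item[(i)] If $H$ is adapted to $B$ and $G\not\subset\Supp H$, then every prime divisor $D\subset F$ satisfies $\mult_D\Theta\geq 1-1/r_D$, where $r_D$ is the denominator of $\mult_D(H|_F)$.
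\item[(ii)] If $X$ is $\bQ$-factorial, then there is a reduced divisor $\Sigma_F\leq\kappa\Theta$ such that $\Theta\leq\Sigma_F+B|_F$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Take a prime divisor $T\subset S$ dominating $D$. Put $e=\mult_Th^*D$ and $b=\mult_TB_S$. Then $1-\mult_D\Theta\leq(1-b)/e$, so we may assume $b<1$. Write $B_Y=S+\sum b_jD_j$. By \cite[Proposition 3.9 and Corollary 3.10]{Sho}, there is an integer $l>0$ such that $l$ times every Weil divisor on $Y$ is Cartier at the generic point of $T$, and
$$b=1-\frac1l+\frac1l\sum_jb_jn_j,\qquad n_j=\mult_T(lD_j|_S)\in\bZ_{\geq0}.$$
Hence $\sum b_jn_j<1$. So no $\psi$-exceptional divisor other than $S$ contains $T$, and at most one $D_j$ with $b_j\geq\frac12$ contains $T$, in which case $n_j=1$.

Since $S\not\subset\Supp\psi^*H$ and $H$ is adapted to $B$, at most one component of $\psi^*H$ containing $T$ has a non-integral coefficient. Let $r'$ be its denominator, or $r'=1$ if there is none. Then
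$$1-b\leq\frac1{lr'}\quad\text{and}\quad e\cdot\mult_D(H|_F)=\mult_T(\psi^*H|_S)\in\frac1{lr'}\bZ.$$
Thus $r_D$ divides $elr'$, and $1-\mult_D\Theta\leq 1/(elr')\leq1/r_D$.

(ii) Apply the construction to $(X,0)$ and $B+\Delta$, with the same $Y$, to get $B^0_S$ and $\Theta^0$. Since $0\leq\psi^{-1}_*B\leq\psi^*B$, we have $B_S^0\leq B_S\leq B_S^0+h^*(B|_F)$. Hence $\Theta^0\leq\Theta\leq\Theta^0+B|_F$. By Theorem \ref{adj}(ii), we may take $\Sigma_F=\Supp\Theta^0$.
\end{proof}

When $G=X$ and $\Delta=0$, we set $\Theta=\Lambda=B$ and $\Sigma_F=0$. Then Theorem \ref{adj} and Lemma \ref{theta} hold trivially.

\subsection{Local volumes and local indices}
For a closed point $p$ of a $k$-dimensional klt pair $(F,B)$, the \emph{local volume} $\widehat\vol(p,F,B)$ is the infimum of $A_{F,B}(v)^k\vol(v)$ over divisorial valuations $v$ centered at $p$. It is at most $k^k$; see \cite{LLX} for these facts. Under a crepant finite Galois morphism of klt singularities, the local volume is multiplied by the degree \cite[Theorem 1.3]{XZ}.

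\begin{lem}[{cf.\ \cite{BJ, XZ}}]\label{locind}
Let $(F,B)$ be a klt pair of dimension $k$, $M$ a nef and big $\bQ$-divisor, and $\alpha>0$. Assume that $A_{F,B}(v)\geq\alpha v(R)$ for all divisorial valuations $v$ and all $0\leq R\sim_\bQ M$. If $H$ is adapted to $B$, then every local index of $H$ is at most $k^k/(\alpha^kM^k)$.
\end{lem}
\begin{proof}
Let $v$ be centered at a closed point $p$. Counting sections gives $\sup_Rv(R)^k\geq M^k/\vol(v)$. Hence $\widehat\vol(p,F,B)\geq\alpha^kM^k$.

Let $r$ be the local index at $p$. A trivialization of $\OO(rH)$ near $p$ defines the normal cyclic cover
$$F'={\rm Spec}\bigoplus_{j=0}^{r-1}\OO(\lfloor jH\rfloor).$$
For $0<j<r$, the product of the summands of degrees $j$ and $r-j$ lies in the maximal ideal of $p$, since otherwise $jH$ would be principal near $p$. So there is a single point $p'$ over $p$. The ramification index along a prime divisor $D$ is $r_D$. As $H$ is adapted to $B$, the crepant pullback $(F',B')$ is klt with $B'\geq0$. Therefore
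$$r\cdot\widehat\vol(p,F,B)=\widehat\vol(p',F',B')\leq k^k,$$
which proves the lemma.
\end{proof}

\section{Lower bounds for log discrepancies}\label{sec gap}
In this section we prove Theorem \ref{thm gap}. Write $\bC(x)=\bC(x_1,\dots,x_k)$, $dx=dx_1\wedge\dots\wedge dx_k$, and $\partial_j=\partial/\partial x_j$.

A tuple $f=(f_1,\dots,f_k)$ is \emph{triangular} if $f_j\in\bC[x_1,\dots,x_j]$ and $\partial_jf_j\neq0$ for all $j$. It is then a transcendence basis, and
\begin{equation}\label{jac}
dx=J_f\cdot\dlog f,\qquad J_f=\prod_j\frac{f_j}{\partial_jf_j}.
\end{equation}
For $w\in\bQ^k$, let $u_w$ be the monomial valuation of $\bC(f)$ with $u_w(f_j)=w_j$, and put $|w|=\max_j|w_j|$.

The first lemma replaces an arbitrary valuation by a monomial one. There is no restriction on the degree of $h$.

\begin{lem}\label{mono}
Let $\sigma_1,\dots,\sigma_n\in\bC[x]$ be nonzero polynomials of degree at most $D$, let $0\neq h\in\bC[x]$, and let $v=\ord_E$ be a divisorial valuation of $\bC(x)$. Then there are a triangular tuple $f$ with $\deg f_j\preccurlyeq D$, a vector $w\in\bZ^k$, and an extension $v'$ of $u_w$ to $\bC(x)$, such that
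$$v'(\sigma_i)=v(\sigma_i)\ \text{for all }i,\qquad v'(h)\leq v(h),\qquad A_{dx}(v')\leq A_{dx}(v).$$
\end{lem}
\begin{proof}
By descending induction on $j$, choose finite sets $S_j\subset\bC[x_1,\dots,x_j]\setminus\{0\}$ for $0\leq j\leq k$, with $\sigma_1,\dots,\sigma_n\in S_k$, such that for $j\geq1$:
\begin{itemize}
\item[(a)] $x_j\in S_j$;
\item[(b)] if $p\in S_j$, then either $\partial_jp\in S_j$, or $\partial_jp=0$ and $p\in S_{j-1}$;
\item[(c)] if $p,q\in S_j$ both involve $x_j$, then $S_{j-1}$ contains all nonzero coefficients of
$$R_{p,q}(Y,Z)={\rm Res}_{x_j}(p-Y,q-Z)\in\bC[x_1,\dots,x_{j-1}][Y,Z].$$
\end{itemize}
Note that $R_{p,q}\neq0$ and $R_{p,q}(p,q)=0$. If $p$ and $q$ have degree at most $N$, then the coefficients of $R_{p,q}$ have degree at most $2N^2$. So we can arrange that all elements of $S=\bigcup_jS_j$ have degree at most $(2D)^{2^k}$.

We obtain $v'$ as a Rees valuation. Let $t$ be a variable, and extend $v$ to $\bC(x,t)$ by $v(\sum g_it^i)=\min_i(v(g_i)+i)$. For $p\in\bC[x]\setminus\{0\}$ put $\tilde p=pt^{-v(p)}$. Let $\mathcal R$ be the normalization of
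$$\bC[\,t,\ \tilde p^{\pm1}\mid p\in S\,].$$
By (a), $\mathcal R$ has fraction field $\bC(x,t)$ and $\tilde h\in\mathcal R[t^{-1}]$. As $v\geq0$ on $\mathcal R$ and $v(t)=1$, no element $\tilde h^N/t$ with $N\geq 0$ lies in $\mathcal R$. By normality, there is therefore a prime divisor $Q\subset{\rm Spec}\,\mathcal R$ with $\ord_Q(t)>0$ and $\ord_Q(\tilde h)\leq0$.

Let $v'$ be the restriction of $\ord_Q/\ord_Q(t)$ to $\bC(x)$. Then $v'(h)\leq v(h)$. Moreover $v'(p)=v(p)$ for all $p\in S$, since $\tilde p$ is a unit of $\mathcal R$.

For $p\in S$, let $\bar p\in\bC(Q)^*$ be the residue of $\tilde p$. Let $L_j\subset\bC(Q)$ be the field generated over $\bC$ by the $\bar p$ with $p\in S_0\cup\dots\cup S_j$. Then $L_0=\bC$. Since normalization is finite, $\bC(Q)$ is finite over $L_k$, so $L_k$ has transcendence degree $k$.

Let $p,q$ be as in (c). The terms of least value in the relation $R_{p,q}(p,q)=0$ give a nontrivial polynomial relation between $\bar p$ and $\bar q$ over $L_{j-1}$. Together with (b), this shows that $L_j/L_{j-1}$ has transcendence degree at most one for every $j$, hence exactly one. Choose $f_j\in S_j$ with $\bar f_j$ transcendental over $L_{j-1}$.

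By (b), the tuple $f$ is triangular and $\partial_jf_j\in S$. The residues $\bar f_1,\dots,\bar f_k$ are algebraically independent, so $v'$ extends $u_w$ for $w=(v(f_j))_j$. Finally, \eqref{jac}, (V1) and (V3) give
$$A_{dx}(v')=v'(J_f)=v(J_f)\leq A_{dx}(v),$$
as required.
\end{proof}

\begin{lem}\label{lip}
Let $f$ be a triangular tuple with $\deg f_j\leq N$, and let $g\in\bC(x)^*$ be a quotient of two polynomials of degree at most $n$. For $w\in\bQ^k$ put
$$\varphi_g(w)=\min\{v(g)\mid v\text{ extends }u_w\}.$$
Then $\varphi_g$ is positively homogeneous, and $|\varphi_g(w)-\varphi_g(w')|\leq2nN^{k-1}|w-w'|$.
\end{lem}
\begin{proof}
Let $p_i\in\bC(f)$ be the coefficients of the characteristic polynomial of $g$ over $\bC(f)$. Take a general line $\ell\subset\bC^k$, and let $C$ be the union of the components of $f^{-1}(\ell)$ dominating $\ell$. By B\'ezout's theorem, $\deg C\leq N^{k-1}$. So $g$ has at most $nN^{k-1}$ poles, counted with multiplicity, on the smooth projective model of $C$.

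Up to sign, $p_i|_\ell$ is an elementary symmetric function of the values of $g$ on the fibers of $C\to\ell$. Hence it also has at most $nN^{k-1}$ poles. Thus $p_i$ is a quotient of polynomials in $f_1,\dots,f_k$ of degree at most $nN^{k-1}$. For a nonzero polynomial $P$, the function $w\mapsto u_w(P(f))$ is positively homogeneous and has Lipschitz constant at most $\deg P$. We conclude by (V4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}]
We may assume that $\epsilon\leq\frac12$ and $v=\ord_E$. Add to $\Gamma$ one half of the sum of $2(k+1+D)$ general hyperplanes. Then subtract $bH_\infty$, where $H_\infty$ is another general hyperplane and $b=D+\deg\Gamma\geq0$. The resulting divisor $\Gamma'$ has degree $k+1$. By Bertini's theorem, $(\bP^k,\Gamma')$ is $\epsilon$-lc. None of these hyperplanes contains the center of $v$, so the log discrepancy of $v$ is unchanged.

Take affine coordinates $x$ on $\bP^k\setminus H_\infty$. For $l$ sufficiently divisible, we have $-l\Gamma'=\ddiv\omega$, where
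$$\omega=g\cdot(dx)^{\otimes l},\qquad g=h\Big/\prod_i\sigma_i^{n_i}.$$
Here $h$ and the $\sigma_i$ are polynomials, $\deg\sigma_i\leq D$, and the numerator and denominator of $g$ have degree at most $l(3D+2k+2)$. We have $A_\omega(v)=A_{\bP^k,\Gamma}(v)$ and $A_{dx}(v)=A_{\bP^k}(v)$.

Take $f$, $w$ and $v'$ from Lemma \ref{mono}. For $0<\delta\leq1$ we get
\begin{equation}\label{compare}
A_\omega(v)-\delta A_{dx}(v)=(1-\delta)A_{dx}(v)+\frac{v(g)}l\geq A_\omega(v')-\delta A_{dx}(v').
\end{equation}
It remains to make the right-hand side nonnegative.

Put $e=[\bC(x):\bC(f)]\leq\prod_j\deg f_j$, so that $e\preccurlyeq D$. Put $\varphi=\frac1l\varphi_{gJ_f^l}$. By \eqref{jac} and (V3), $\varphi(z)$ is the minimum of $A_\omega$ over the extensions of $u_z$. Hence (V4) and the $\epsilon$-lc condition give
$$\varphi(z)\geq\epsilon/e\qquad\text{for all }z\in\bZ^k\setminus\{0\}.$$
By Lemma \ref{lip}, there is a number $1\leq L\preccurlyeq D$, independent of $l$, which is a Lipschitz constant for both $\varphi$ and $\varphi_{1/J_f}$. In particular,
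\begin{equation}\label{upper}
A_{dx}(v')=v'(J_f)\leq-\varphi_{1/J_f}(w)\leq L|w|.
\end{equation}

If $w=0$, then $v'$ is trivial and we are done. Otherwise let $Q=\lceil2eL/\epsilon\rceil$. By Dirichlet's approximation theorem, there are an integer $1\leq q\leq Q^k$ and $z\in\bZ^k$ with
$$\Big|\frac{qw}{|w|}-z\Big|\leq\frac1Q.$$
As $Q\geq2$, we have $z\neq0$. So $q\varphi(w)/|w|\geq\epsilon/e-L/Q\geq\epsilon/(2e)$, and
\begin{equation}\label{lower}
A_\omega(v')\geq\varphi(w)\geq\frac{\epsilon}{2eQ^k}|w|.
\end{equation}
By \eqref{upper} and \eqref{lower}, the right-hand side of \eqref{compare} is nonnegative whenever $\delta\leq\epsilon/(2eLQ^k)$. The bounds on $e$ and $L$ do not depend on $v$, so the theorem follows.
\end{proof}

We will apply the theorem in the following form.

\begin{cor}\label{cor gap}
Let $W$ be a smooth projective variety of dimension $k\leq d$, and $L$ a divisor such that $|L|$ is base point free and birational. Let $\pi:W\to\bP^k$ be given by $k+1$ general sections of $L$. For a divisorial valuation $v$ of $\bC(W)$, put $\|v\|=A_{\bP^k}(v|_{\bC(\bP^k)})>0$.
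\begin{itemize}
\item[(i)] If $R$ is an effective nef $\bQ$-divisor on $W$, then $v(R)\leq(R\cdot L^{k-1})\|v\|$.
\item[(ii)] Let $D$ be a positive integer. There is $0<\delta\leq1$, depending only on $d$, $D$ and $\epsilon$, with $1/\delta\preccurlyeq D/\epsilon$ and the following property. Let $(W,\Gamma)$ be an $\epsilon$-lc sub-pair with $K_W+\Gamma\sim_\bQ0$. Assume that $\Gamma\leq\Sigma+C$, where $\Sigma$ is reduced, $C\geq0$, and
$$L^k\leq D,\qquad\Sigma\cdot L^{k-1}\leq D,\qquad C\cdot L^{k-1}\leq1.$$
Then $A_{W,\Gamma}(v)\geq(\delta-C\cdot L^{k-1})\|v\|$ for all $v$.
\end{itemize}
\end{cor}
\begin{proof}
(i) Let $W\to\overline W\to\bP^k$ be the Stein factorization. The divisor $\pi^*\pi_*R-R$ is anti-nef over $\overline W$ and has effective pushforward to $\overline W$. By the negativity lemma it is effective. Now apply (V5) to $\pi_*R$.

(ii) Write $-l\Gamma=\ddiv\omega$ with $\omega=g\cdot(dx)^{\otimes l}$. Let $e=L^k=\deg\pi$, and let $p_1,\dots,p_e$ be the coefficients of the characteristic polynomial of $g$ over $\bC(x)$. For $p_i\neq0$, put
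$$\Gamma_i=-\frac1{il}\ddiv\big(p_i\cdot(dx)^{\otimes il}\big).$$
This is a $\bQ$-divisor of degree $k+1$ on $\bP^k$. By (V1), (V2) and (V4), every divisorial valuation $u$ of $\bC(x)$ satisfies
\begin{equation}\label{push}
\min\{A_{W,\Gamma}(v)\mid v\text{ extends }u\}=\min_iA_{\bP^k,\Gamma_i}(u).
\end{equation}
In particular, each $(\bP^k,\Gamma_i)$ is $\frac\epsilon e$-lc.

Let $R_\pi\sim K_W+(k+1)L$ be the ramification divisor. The intersection of $k-1$ general members of $|L|$ is birational to a plane curve of degree at most $e$. By adjunction, $R_\pi\cdot L^{k-1}\leq e(e-3)+2e\leq e^2$. So $\Sigma_0=\Supp\pi_*(\Sigma+R_\pi)$ has degree at most $D+D^2$. Applying \eqref{push} to the prime divisors of $\bP^k$, we find
$$\Gamma_i-\pi_*C\leq\Sigma_0.$$
The left-hand side has nonnegative degree, so its negative part has degree at most $\deg\Sigma_0$. It defines an $\frac\epsilon e$-lc sub-pair. By Theorem \ref{thm gap} and (V5),
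$$A_{\bP^k,\Gamma_i}(u)=A_{\bP^k,\Gamma_i-\pi_*C}(u)-u(\pi_*C)\geq(\delta-C\cdot L^{k-1})A_{\bP^k}(u)$$
with $1/\delta\preccurlyeq D/\epsilon$. We conclude by \eqref{push}.
\end{proof}

\section{Polarizations with bounded local indices}\label{sec index}
In this section we construct birational models of non-klt centers and prove Theorem \ref{thm index}. The following setting is also used in Section \ref{sec lc}.

\begin{setting}\label{set}
Let $(X,B,H)$ be a polarized pair of dimension at most $d$, and let $m=m(H)$. Then $|K_X+\lceil mH\rceil|$ is birational. Fix an effective $R\sim_\bQ2H-(K_X+B)$. Choose a countable union $Z$ of proper closed subsets such that:
\begin{itemize}
\item[(a)] $Z$ contains $\Sing X$ and the supports of $B$, $H$ and $R$;
\item[(b)] $|K_X+\lceil mH\rceil|$ is free and defines an embedding on an open set containing $X\setminus Z$, and Lemma \ref{cut} applies to points outside $Z$;
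\item[(c)] every center $G\not\subset Z$ as in \S\ref{sub adj} is a general member of a covering family, in the sense required by Theorem \ref{adj}(iii).
\end{itemize}
For (c), note that the data $(G,\Delta)$ lie in countably many families of finite type. By Noetherian induction, each of these splits into finitely many families which either do not cover $X$ or consist of general members. We put into $Z$ the closures of the loci swept out by the former. We are free to enlarge $Z$.

By the minimality of $m$, there are distinct points $x,y\notin Z$ for which the sequence in Lemma \ref{cut} satisfies
\begin{equation}\label{ma}
m\leq a_s+1.
\end{equation}
We fix this sequence. Note that $G_i\not\subset Z$ for every $i$. For $i<s$, put
$$V_i=(m+2)^{k_i}H^{k_i}\cdot G_i=\big((m+2)/t_i\big)^{k_i}.$$
When $i$ is fixed, we drop it from the notation. We then write $F$ for the normalization of $G$, put $H_F=H|_F$, and let $\Theta$ be the boundary from \S\ref{sub adj}.
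\end{setting}

\begin{lem}\label{model}
Fix $i<s$. There are a resolution $\mu:W\to F$ and a divisor $L$ on $W$, with $|L|$ base point free and birational, such that:
\begin{itemize}
\item[(i)] $1\leq L^k\leq(m+2)\mu^*H_F\cdot L^{k-1}\leq V$; in particular $t\leq m+2$;
\item[(ii)] if $\Sigma_F\leq\kappa\Theta$ is reduced, and $\Sigma$ is the sum of $\mu_*^{-1}\Sigma_F$ and all $\mu$-exceptional prime divisors, then $\Sigma\cdot L^{k-1}\leq c_1V$, where $c_1\geq1$ depends only on $d$.
\end{itemize}
\end{lem}
\begin{proof}
Since $H$ is adapted to $B$, we have $\lceil mH\rceil\leq B+mH$. Hence
$$(m+2)H\sim_\bQ K_X+\lceil mH\rceil+R',$$
where $R'\geq0$ is supported in $Z$. Resolve the base locus of $|K_X+\lceil mH\rceil|$ by a birational morphism which is an isomorphism over the points outside $Z$. Let $W$ be a resolution of the strict transform of $G$, and $L$ the pullback of the free part. By (b), $|L|$ is birational, and
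$$L\leq_\bQ(m+2)\mu^*H_F.$$
Both sides are nef, so (i) follows.

Applying (i) for all indices and using Lemma \ref{cut}(ii), we get $a\leq7d^2m$. By Theorem \ref{adj}(i) and the bigness of $H_F$,
$$K_F+\Theta\leq_\bQ(K_X+B+\Delta)|_F+H_F\leq_\bQ(a+3)H_F.$$
Also $0\leq_\bQ K_W+(k+1)L$, as this is the class of the ramification divisor of a general projection to $\bP^k$. Therefore
\begin{align*}
\mu_*\big(K_W+\Sigma+(4k+2)L\big)&\leq\kappa(K_F+\Theta)-(\kappa-1)K_F+(4k+2)\mu_*L\\
&\leq_\bQ c_2(m+2)H_F
\end{align*}
for an integer $c_2$ depending only on $d$. Since $\Sigma$ is reduced and $|L|$ is free and birational, \cite[Lemma 3.2]{HMX13} gives the first inequality in
$$\Sigma\cdot\big((4k+2)L\big)^{k-1}\leq2^k\vol\big(K_W+\Sigma+(4k+2)L\big)\leq(2c_2)^kV.$$
This proves (ii).
\end{proof}

The case $i=0$ of Lemma \ref{model}(i) says that every polarized pair of dimension $n$ satisfies
\begin{equation}\label{volm}
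H^n\geq(m(H)+2)^{-n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm index}]
We use Setting \ref{set}, and may assume $m\geq2d+2$. Choose $i<s$ for which $t=t_i$ is largest. By \eqref{ma} and Lemma \ref{cut}(ii), $m\leq d(2dt+1)+1$. Hence $m\leq4d^2t$ and $V\leq(8d^2)^d$.

Let $\Sigma_F$ be the support of the fractional part of $H_F$. By Lemma \ref{theta}(i), $\Sigma_F\leq2\Theta$. Take $W$, $L$ and $\Sigma$ from Lemma \ref{model}. The fractional part of $\mu^*H_F$ is supported in $\Sigma$. Every coefficient of $\mu^*H_F$ has denominator at most $r$, since $H$ has local index at most $r$ everywhere.

As $L$ is nef and Cartier, at most $c_1V$ components of $\Sigma$ have nonzero intersection with $L^{k-1}$. So the positive rational number $\mu^*H_F\cdot L^{k-1}$ has denominator at most $r^{c_1V}$. By Lemma \ref{model}(i),
$$m+2\leq\frac{V}{\mu^*H_F\cdot L^{k-1}}\leq Vr^{c_1V}.$$
Since $V$ is bounded in terms of $d$, this gives $m\preccurlyeq r$.
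\end{proof}

\section{Log canonical polarizations}\label{sec lc}
In this section we prove Theorem \ref{thm lc}. Let $(X,B)$ and $H$ be as in that theorem. Then $(X,B,H)$ is a polarized pair, and we use Setting \ref{set}. As $3H-B$ is big, we may assume that $Z$ contains the support of an effective $\bQ$-divisor $\bQ$-linearly equivalent to it.

\begin{lem}\label{key}
For every $i<s$, we have $t_i/(a_i+1)\preccurlyeq V_i/\epsilon$.
\end{lem}
\begin{proof}
Fix $i$. Take $\Lambda$ from Theorem \ref{adj}(iii), $\Sigma_F$ from Lemma \ref{theta}(ii), and then $W$, $L$ and $\Sigma$ from Lemma \ref{model}. Let $\delta$ be given by Corollary \ref{cor gap}(ii) for $D=\lceil c_1V\rceil$, so that $1/\delta\preccurlyeq V/\epsilon$. Put
$$\eta=\mu^*H_F\cdot L^{k-1}\leq\frac{V}{m+2}\leq\frac Vt.$$
If $(a+5)\eta>\delta/2$, then $t\leq2(a+5)V/\delta$ and we are done. So assume that
\begin{equation}\label{small}
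(a+5)\eta\leq\delta/2.
\end{equation}
We will show that $F$ carries a polarized pair with controlled local indices.

Since $K_X+B\sim_\bQ H$, Theorem \ref{adj}(i) and the bigness of $H_F$ give a $\bQ$-divisor $B_F\geq\Theta$ with
$$K_F+B_F\sim_\bQ(a+2)H_F.$$
Choose $0\leq J\sim_\bQ H_F$ and put $\Gamma_F=\Lambda-J$. The sub-pair $(F,\Gamma_F)$ is $\epsilon$-lc, and $K_F+\Gamma_F\sim_\bQ0$. Moreover,
$$N=B_F-\Gamma_F\sim_\bQ(a+2)H_F$$
is effective and nef.

Write $K_W+\Gamma=\mu^*(K_F+\Gamma_F)$. We have $\Gamma_F\leq\Theta\leq\Sigma_F+B|_F$, and all coefficients of $\Gamma$ are less than one. Hence
$$\Gamma\leq\Sigma+C,\qquad C=\mu^*(B|_F).$$
By the choice of $Z$, we have $B|_F\leq_\bQ3H_F$, so $C\cdot L^{k-1}\leq3\eta\leq1$. By Corollary \ref{cor gap} and \eqref{small}, every divisorial valuation $v$ satisfies
$$A_{F,B_F}(v)=A_{W,\Gamma}(v)-v(N)\geq\big(\delta-3\eta-(a+2)\eta\big)\|v\|\geq\frac\delta2\|v\|.$$
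In particular, $(F,B_F)$ is a klt pair. By Lemma \ref{theta}(i), $H_F$ is adapted to $B_F$.

Let $M=(m+2)H_F$, so that $M^k=V\geq1$. For $0\leq R\sim_\bQ M$, Corollary \ref{cor gap}(i) and Lemma \ref{model}(i) give
$$v(R)\leq V\|v\|\leq\frac{2V}\delta A_{F,B_F}(v).$$
By Lemma \ref{locind}, all local indices of $H_F$ are at most $r=(2kV/\delta)^k\preccurlyeq V/\epsilon$.

Now put $n=\lceil a\rceil+2$. Then $(F,B_F,nH_F)$ is a polarized pair whose local indices are at most $r$. By \eqref{volm} and Theorem \ref{thm index},
$$t/n=\big((nH_F)^k\big)^{-1/k}\leq m(nH_F)+2\preccurlyeq r.$$
Since $n\leq3(a+1)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lc}]
We show by descending induction on $i$ that
\begin{equation}\label{ind}
\frac{m}{a_i+1}\preccurlyeq\frac1\epsilon.
\end{equation}
There are at most $d$ steps, and the case $i=0$ is the theorem. The case $i=s$ is \eqref{ma}.

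Assume that $m\leq\lambda(a_{i+1}+1)$ with $1\leq\lambda\preccurlyeq1/\epsilon$. By Lemma \ref{cut}(ii),
$$m\leq(2d+2)\lambda\cdot\max\{a_i+1,\ t_i\}.$$
If $t_i\leq a_i+1$, this gives \eqref{ind}. Otherwise $m/t_i\leq(2d+2)\lambda\preccurlyeq1/\epsilon$, and hence $V_i\preccurlyeq1/\epsilon$. By Lemma \ref{key}, $t_i/(a_i+1)\preccurlyeq1/\epsilon$. Multiplying the bounds for $m/t_i$ and $t_i/(a_i+1)$ gives \eqref{ind}.
\end{proof}

\section{Proof of the main theorem}\label{sec main}
We use the following standard consequence of Kodaira's lemma and Bertini's theorem. If $X$ is $\epsilon$-lc and $D$ is a nef and big $\bQ$-divisor, then there is $0\leq B\sim_\bQ D$ such that $(X,B)$ is $\frac\epsilon2$-lc.

\subsection{Pseudo-effective thresholds}
\begin{lem}\label{fano}
Let $F$ be an $\epsilon$-lc Fano variety of dimension $1\leq n\leq d$. If $-K_F\equiv\tau H$ for an ample Weil divisor $H$ and $\tau\in\bQ$, then $\tau\preccurlyeq1/\epsilon$.
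\end{lem}
\begin{proof}
We may assume $\tau\geq1$. As $F$ is a klt Fano variety, $-K_F\sim_\bQ\tau H$.

On a small $\bQ$-factorialization $F'$ of $F$, take $0\leq B\sim_\bQ-2K_{F'}$ with $(F',B)$ $\frac\epsilon2$-lc. Theorem \ref{thm lc} applies to the polarization $-K_{F'}$. By \eqref{volm},
\begin{equation}\label{fanovol}
1/(-K_F)^n\preccurlyeq1/\epsilon.
\end{equation}

Consider the projective cone $Y$ over $(F,H)$ and its partial resolution $Y'$:
$$Y={\rm Proj}\bigoplus_{q\geq0}\bigoplus_{j=0}^qH^0(F,\OO_F(jH)),\qquad Y'={\rm Proj}_F\bigoplus_{q\geq0}\bigoplus_{j=0}^q\OO_F(jH).$$
The morphism $p:Y'\to F$ is equidimensional, and is a $\bP^1$-bundle over the smooth locus of $F$. It has disjoint $\bQ$-Cartier sections $S_0$ and $S_\infty\sim_\bQ S_0+p^*H$. The morphism $Y'\to Y$ contracts $S_0$, and $S_\infty$ is the pullback of an ample divisor of volume $H^n$. Since $K_{Y'}+S_0+S_\infty\sim_\bQ p^*K_F$, we have
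$$K_{Y'}-(\tau-1)S_0\sim_\bQ-(\tau+1)S_\infty.$$
So the left-hand side is the pullback of $K_Y$. Hence $-K_Y$ is ample, $A_Y\geq A_{Y'}$, and
\begin{equation}\label{conevol}
(-K_Y)^{n+1}=(\tau+1)^{n+1}H^n\geq\tau(-K_F)^n.
\end{equation}

We check that $Y'$ is $\epsilon$-lc. Let $v=\ord_E$ for a prime divisor $E$ over $Y'$. If $E$ dominates $F$, its center meets the smooth locus of $Y'$, so $A_{Y'}(v)\geq1$. Otherwise $u=v|_{\bC(F)}$ is a $\bZ$-valued divisorial valuation. The pair $(Y',S_0+S_\infty)$ is crepant birational over $F$ to $(F\times\bP^1,F\times\{0,\infty\})$. Therefore
$$A_{Y'}(v)\geq A_{Y',S_0+S_\infty}(v)\geq A_F(u)\geq\epsilon.$$
Thus $Y$ is an $\epsilon$-lc Fano variety. The lemma follows from Theorem \ref{bab}, \eqref{fanovol} and \eqref{conevol}.
\end{proof}

\begin{cor}\label{psef}
Let $X$ be a $\bQ$-factorial $\epsilon$-lc projective variety of dimension $d$, and $H$ a nef and big Weil divisor. Then $K_X+qH$ is pseudo-effective for some positive integer $q\preccurlyeq1/\epsilon$.
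\end{cor}
\begin{proof}
Let $q$ be a positive integer such that $K_X+qH$ is not pseudo-effective. Take $0\leq B\sim_\bQ qH$ with $(X,B)$ $\frac\epsilon2$-lc. By \cite[Corollary 1.3.3]{BCHM}, some $(K_X+B)$-MMP ends with a Mori fiber space $X'\to T$. The variety $X'$ is $\frac\epsilon2$-lc.

The pushforward $H'$ of $H$ is big, hence ample over $T$. So $K_{X'}+\tau H'$ is numerically trivial over $T$ for some rational $\tau>q$. Applying Lemma \ref{fano} to a general fiber, we get $q<\tau\preccurlyeq1/\epsilon$. This proves the corollary.
\end{proof}

\subsection{Reduction to log canonical polarizations}
\begin{proof}[Proof of Theorem \ref{main}]
After taking a small $\bQ$-factorialization, we may assume that $X$ is $\bQ$-factorial. Take $q$ from Corollary \ref{psef}, and $0\leq B\sim_\bQ2qH$ with $(X,B)$ $\frac\epsilon2$-lc. Then $K_X+B$ is big. By \cite{BCHM}, a $(K_X+B)$-MMP gives a $\bQ$-factorial minimal model $(X',B')$, which is again $\frac\epsilon2$-lc.

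Let $H'$ be the pushforward of $H$, and put $N=K_{X'}+2qH'$. This is a nef and big Weil divisor with $N\sim_\bQ K_{X'}+B'$. Moreover,
$$2N-B'\sim_\bQ2(K_{X'}+qH')$$
is pseudo-effective. By Theorem \ref{thm lc}, $n=m(N)\preccurlyeq1/\epsilon$.

On a common resolution of $X$ and $X'$, the pullback of $K_X+B$ is the sum of the pullback of $K_{X'}+B'$ and an effective divisor. So $n(K_X+2qH)$ is potentially birational on $X$. Since $H-K_X$ is pseudo-effective, $n(2q+1)H$ is potentially birational too.

Put $m_0=n(2q+1)+1$, so that $m_0\preccurlyeq1/\epsilon$. For every integer $m\geq m_0$, both $mH-K_X$ and $mH$ are potentially birational. Hence $|mH|$ and $|K_X+mH|$ are birational. Finally, the birationality of $|m_0H|$ gives $H^d\geq m_0^{-d}$.
\end{proof}

\end{document}
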